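# Kobayashi hyperbolicity in degree O(n log n) and a defect relation for general hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a very ample line bundle on a projective manifold $Y$ of dimension $n$. We prove that a Zariski-general $D\in|A^d|$ is hyperbolic, with hyperbolically embedded complement, whenever $d\ge 750(n+3)\log(n+3)$. We also prove a Second Main Theorem with coefficient $d-O(n\log d)$, valid for all entire curves. In particular, the defect of $D$ is $O(n\log d/d)$. Both bounds are optimal up to a constant multiple of the logarithmic factor.

## 1. Introduction

Throughout, *general* means belonging to a nonempty Zariski-open set, and entire curves are nonconstant. We use the standard functions $T_f$, $m_f$, $N_f$ and $N_f^{(l)}$ of Nevanlinna theory [NW], the last being the counting function truncated at level $l$. The symbol $\|$ means that an inequality holds for all radii $\rho>1$ outside a set of finite Lebesgue measure.

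### Previous results

Let $Y$ be a complex projective manifold of dimension $n\ge2$, and let $A$ be very ample. Brotbek and Deng [BD] treat a general $D\in|A^d|$ with
$$d\ge (n+2)^{n+3}(n+1)^{n+3}.$$
They prove that $Y\setminus D$ is hyperbolically embedded, and that $T_f(\rho,A)\le N_f^{(1)}(\rho,D)$ up to the usual error term. They also prove that the orbifold $(Y,(1-\frac1d)D)$ and the cyclic cover of degree $d$ are hyperbolic. Huynh, Vu and Xie [HVX] had obtained this inequality for algebraically nondegenerate curves in $\mathbb P^n$ when $d\ge15(5n+1)n^n$.

The best later results known to me are the following.

* **General hypersurfaces.** Bérczi and Kirwan [BK], using work of Riedl and Yang [RY], prove that a general hypersurface of $\mathbb P^n$ is hyperbolic for $d\ge16(2n-3)^3(10n-11)$. In arbitrary dimension I know of no bound of order smaller than $n^4$ for general, or even very general, hypersurfaces or their complements.
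* **Almost every hypersurface.** For large $n$, Guo, Hou and Xie [GHX1] prove that almost every hypersurface of $\mathbb P^n$, in the sense of measure, is hyperbolic for $d\ge2n-2$ and has hyperbolic complement for $d\ge2n+1$. They report extensions to orbifolds and cyclic covers. These thresholds are sharp, but, as the authors point out, the result does not by itself imply hyperbolicity for a very general equation.
* **Dimension two.** Much sharper results have been proved or announced for surfaces [XZ, GHX2, S].

### The new result

**Theorem A.** *Let $Y$ be a complex projective manifold of dimension $n\ge2$, and let $A$ be very ample. Let $d\ge2$, put*
$$k=\lceil (n+3)\log d\rceil,$$
*and assume $d\ge121k$. This assumption holds whenever*
$$d\ge750\,(n+3)\log(n+3).$$
*Then a general $D\in|A^d|$ has the following properties.*

1. *$D$ is Kobayashi hyperbolic, and $Y\setminus D$ is hyperbolically embedded in $Y$.*
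2. *Every entire curve $f:\mathbb C\to Y$ satisfies*
$$(d-120k)\,T_f(\rho,A)\le N_f^{(k-1)}(\rho,D)\quad\|.$$
*In particular, $T_f(\rho,A)\le N_f^{(1)}(\rho,D)\ \|$, and*
$$\delta_f(D):=\liminf_{\rho\to\infty}\Big(1-\frac{N_f(\rho,D)}{d\,T_f(\rho,A)}\Big)\le\frac{120k}{d}.$$
3. *For every integer $\mu\ge kd/(d-120k)$, the orbifold $(Y,(1-\frac1\mu)D)$ is hyperbolic: no entire curve has multiplicity at least $\mu$ at all its intersections with $D$. This applies to every $\mu\ge121k$, and in particular to $\mu=d$.*
4. *If such a $\mu$ divides $d$, the cyclic cover of degree $\mu$ branched along $D$ is Kobayashi hyperbolic.*

Thus all four conclusions of [BD] hold in degree $O(n\log n)$, on a Zariski-open set, with a bound independent of $(Y,A)$. For $\mathbb P^n$ this improves the quartic bound of [BK]. The coefficient $1$ in the Second Main Theorems of [HVX, BD] becomes $d-O(n\log d)$, at truncation level $O(n\log d)$. As $d\to\infty$, this is asymptotic to the coefficient $d-n-1$ that Griffiths conjectured for nondegenerate curves in $\mathbb P^n$.

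For $Y=\mathbb P^n$, assertion 1 fails when $d\le2n$, because some line meets $D$ in at most two points (Zaidenberg; see [GHX1, §1.1]). Also, through each point of $D$ there is a line with contact order at least $n$. Parametrizing this line with the contact point at infinity gives $\delta_f(D)\ge n/d$. So only constants and logarithmic factors can be improved. We do not remove the logarithms, and we do not reach the sharp thresholds that [GHX1] obtains for almost every equation.

### Method

We prove an inequality for algebraic curves in a jet space, and transfer it to entire curves. The auxiliary polynomials come from a dimension count, in the tradition of Thue, Siegel, Roth and Faltings–Wüstholz [FW]. They depend on both the jet and the equation of $D$, and we differentiate them only with respect to the equation. This is why the tangent bundle of $Y$ plays no role.

Varying the equation goes back to Clemens, Ein, Voisin [V] and Siu [Si]. Lemma 3 is in the spirit of [RY]. Lemma 5 is an analogue for jets of the positivity of kernel bundles used in [V]. Related height bounds for subspaces containing a point evaluation appear in [GHX1].

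## 2. Jets and test curves

Put $\nu=n+1$. The inequality $d\ge121k\ge605\log d$ forces $\log d>8$. Hence
$$8\nu\le k,\qquad \nu(2+\log k)\le k,\qquad (11/4)^k\ge d^{\nu+2}.\tag{1}$$

Embed $Y$ in $\mathbb P^M$ by $A$. Let $\widehat Y\subset\mathbb C^{M+1}\setminus\{0\}$ be its punctured cone, which is smooth of dimension $\nu$. Elements of $S=H^0(Y,A^d)$ are homogeneous regular functions on $\widehat Y$.

Let $J\subset\mathbb C^{(M+1)k}$ be the variety of jets in $\widehat Y$,
$$z(t)=z_0+z_1t+\dots+z_{k-1}t^{k-1}\pmod{t^k}.$$
The coordinates of $z_j$ are said to have *order* $j$. The torus $\mathbb T=(\mathbb C^*)^2$ acts on $J$ by $z(t)\mapsto\alpha z(\beta t)$. For $G\in S$, write
$$G(z(t))=\sum_{j<k}G^{[j]}(z)\,t^j .$$
Each $G^{[j]}$ is regular on $J$ and has character $\alpha^d\beta^j$.

**Lemma 1.** *For each $G\in S$ there is a constant $c$ such that $|G^{[j]}(z)|\le c\|z\|^d$ on $J$.*

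*Proof.* After permuting coordinates, write $z(t)=(\ell(t),\zeta(t))$, where $\ell(0)$ is a coordinate of $z_0$ of largest modulus. Then $x=\zeta(0)/\ell(0)$ lies in the closed unit polydisc. On the corresponding affine chart of $Y$, the section $G$ is represented by a polynomial $\phi$. Taylor's formula gives
$$G(z(t))=\sum_{|\gamma|<k}\frac{\partial^\gamma\phi(x)}{\gamma!}\,\ell(t)^{d-|\gamma|}\big(\zeta(t)-x\ell(t)\big)^\gamma .$$
Since $d\ge k$, the bound follows. ∎

We shall use the following observation over $\mathbb C$ and over function fields.

(∗) *If $z_0,z_1$ are linearly independent, then evaluation at $z(t)$ maps the forms of degree $e$ onto the polynomials modulo $t^l$, for every $l\le\min(k,e+1)$.*

Indeed, choose linear forms $\ell,\eta$ vanishing to orders exactly $0,1$ on $z(t)$, and evaluate the forms $\ell^{e-j}\eta^j$.

For $2\le r\le k$, let $J_r\subset J$ be the set of jets for which $z_0,\dots,z_{r-1}$ form a basis of the span of all the $z_j$. It is locally closed and $\mathbb T$-invariant. The first $r$ coefficients depend on at most $\nu r$ parameters, and each remaining coefficient on at most $r$. Thus
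$$\dim J_r\le r(k+\nu).\tag{2}$$

A **test curve of rank $r$** consists of a smooth connected projective curve $C$, a line bundle $H$ on $C$, and tuples $z_0,\dots,z_{k-1}\in H^0(C,H)^{M+1}$, such that $z(c)\in J_r$ for general $c\in C$. Here $z(c)$ is defined up to a scalar. Let $U$ be the divisor of common zeros of the coordinates of $z_0$, and put
$$h=\deg H,\qquad u=\deg U .$$
Then $0\le u\le h$. By Lemma 1, each $G^{[j]}(z)$ is a regular section of $H^d$.

**Theorem B.** *A general $F\in S$ has the following property. For every test curve, and every effective divisor $E$ on it with $\deg E\le dh$ such that all the $F^{[j]}(z)$ vanish along $E$,*
$$\deg E\le 119.5\,kh+23\,du .$$

We prove this in Sections 3–5.

## 3. Auxiliary polynomials

Fix $r$ and put $N=r(k+\nu)$. For $\mathbf G=(G_0,\dots,G_N)\in S^{N+1}$ and $y\in\mathbb C^N$, write
$$G_y=G_0+y_1G_1+\dots+y_NG_N .$$

**Proposition 2.** *Let $B\subset J_r$ be irreducible, locally closed and $\mathbb T$-invariant. There are positive integers $p$ and $b=11pN/k$, and finitely many polynomials $P_i(z,\mathbf G,y)$, with the following properties.*

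* (a) *Each $P_i$ is a $\mathbb T$-eigenvector, homogeneous of degree at most $22kp$ in $z$, and of degree at most $b$ in $y$.*
* (b) *For every $z\in B$, each $P_i(z,\cdot,\cdot)$ vanishes to order at least $p$ along the set where $G_y(z(t))\equiv0 \pmod{t^k}$.*
* (c) *For some $(z,\mathbf G)\in B\times S^{N+1}$, the polynomials $P_i(z,\mathbf G,\cdot)$ span a space of dimension at least $\frac12\dim\mathbb C[y]_{\deg\le b}$.*

*Proof.* Put $a=\dim B$ and $L=a+N$. By (2), $a\le N$. Let $p\to\infty$ through multiples of $k$, and put $m=11p$, so that $b=Nm/k$.

Give each coordinate of order $j$ the weight $j+1/d$, and give each $y_i$ the weight $k$. The subscript $\le x$ denotes the part of weight at most $x$. The coordinate ring $R$ of the affine closure of $B$ is graded, and
$$\dim R_{\le x}\sim v\,x^a/a!\qquad\text{for some }v>0 .$$

*Step 1: many monomials have small degree.* Fix a monomial order. The standard monomials form a basis of $R$. As for any monomial ideal, they can be partitioned into finitely many sets, each consisting of a fixed monomial times all monomials in some set $\Sigma$ of variables (a Stanley decomposition). Only the sets with $|\Sigma|=a$ contribute to the leading term of $\dim R_{\le x}$.

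The variables in $\Sigma$ are algebraically independent on $B$. Hence at most $\nu(j+1)$ of them have order $\le j$, for every $j$.

Up to a bounded shift, the monomials of weight at most $am$ in such a set are the lattice points of a simplex in $\mathbb R^\Sigma$. Shrink this simplex by raising the weights of the variables of order zero from $1/d$ to $1$. Its volume is divided by at most $d^\nu$. If $w_\sigma$, for $\sigma\in\Sigma$, are the new weights, the mean of the sum of the coordinates on the smaller simplex is
$$\frac{am}{a+1}\sum_{\sigma\in\Sigma}\frac1{w_\sigma}
<m\nu\Big(1+\sum_{j=1}^{k-1}\frac1j\Big)\le km,$$
by (1). By Markov's inequality, the sum of the coordinates is at most $2km$ on more than half of this simplex.

Let $V_1\subset R$ be the span of the standard monomials of weight at most $am$ and degree at most $2km=22kp$. We have shown that
$$\dim V_1\ge(1+o(1))\,\frac{v}{2d^\nu}\,\frac{(am)^a}{a!}.$$
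Put
$$V=V_1\otimes\mathbb C[y]_{\deg\le b},\qquad \Theta=vk^{-N}(Lm)^L/L! .$$
The number $\binom La(a/L)^a(N/L)^N$ is the largest term in the expansion of $(a/L+N/L)^L$, so it is at least $1/(L+1)$. Therefore
$$\dim V\ge(1+o(1))\,\frac{\Theta}{2(L+1)d^\nu}.\tag{3}$$

*Step 2: counting conditions.* Let $R'$ be generated over $R$ by all the functions $G^{[j]}|_B$. By Lemma 1 these are locally bounded on the closure of $B$, hence integral over $R$. So $R'$ is graded, finite over $R$, and has the same fraction field. In particular, $\dim R'_{\le x}\sim vx^a/a!$.

Let $\mathbb F=\mathbb C(S^{N+1})$, and regard $\mathbf G$ as the generic tuple. The graded domain $\mathcal A=R'\otimes_{\mathbb C}\mathbb F[y]$ satisfies
$$\dim_{\mathbb F}\mathcal A_{\le x}\sim vk^{-N}x^L/L!,\qquad V\otimes\mathbb F\subset\mathcal A_{\le Lm}.$$
The element $g_j=G_y^{[j]}\in\mathcal A$ has weight at most $k+j+1$.

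By (∗), the determinant $\delta=\det(G_i^{[j]})_{1\le i\le k,\ 0\le j<k}$ is nonzero. After inverting $\delta$, we can use $g_0,\dots,g_{k-1},y_{k+1},\dots,y_N$ as polynomial variables in place of $y$. Thus the ideals
$$\mathfrak p_j=\mathcal A\cap(g_0,\dots,g_{j-1})\,\mathcal A[1/\delta]\qquad(0\le j\le k)$$
are prime, with $\dim\mathcal A/\mathfrak p_j=L-j$ and $g_j\in\mathfrak p_{j+1}\setminus\mathfrak p_j$.

Let $\chi_j(x)$ be the dimension of the image of $\mathcal A_{\le x}$ in $\mathcal A/\mathfrak p_j$. The Hilbert–Serre theorem, applied to the associated graded ring, gives
$$\chi_j(x)\sim v_j\,x^{L-j}/(L-j)!,\qquad v_0=vk^{-N}.$$
Multiplication by $g_j$ is injective modulo $\mathfrak p_j$, so
$$\chi_{j+1}(x)\le\chi_j(x)-\chi_j(x-k-j-1).$$
Integrating in $x$ gives $v_{j+1}\le(k+j+1)v_j$. Hence $v_k\le v_0\,(2k)!/k!$.

Let $\mathcal V\subset V\otimes\mathbb F$ consist of those $P$ whose derivatives of order $<p$ in $y_1,\dots,y_k$, including $P$ itself, all lie in $\mathfrak p_k$. Its codimension is at most
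$$\binom{p+k-1}{k}\chi_k(Lm)
\le(1+o(1))\binom{2k}{k}\Big(\frac pm\Big)^k\Theta
\le(1+o(1))\Big(\frac4{11}\Big)^k\Theta .$$
By (1) and (3), this is at most $(1+o(1))\,2(L+1)d^{-2}\dim V$. Since $L\le3k^2$ and $d\ge121k$, we can fix $p$ so large that
$$\dim_{\mathbb F}\mathcal V\ge\tfrac12\dim V .$$

*Step 3: conclusion.* The space $\mathcal V$ is $\mathbb T$-stable. Choose a basis of eigenvectors and clear denominators in $\mathbf G$. This gives polynomials $P_i$ satisfying (a).

The derivations $\partial/\partial g_j$ are linear combinations of $\partial/\partial y_1,\dots,\partial/\partial y_k$ with coefficients independent of $y$. So $P_i\in(g_0,\dots,g_{k-1})^p\mathcal A[1/\delta]$. Consequently, all derivatives of $P_i$ of order $<p$ in $(\mathbf G,y)$ vanish on a nonempty open subset of
$$Z=\{(z,\mathbf G,y)\in B\times S^{N+1}\times\mathbb C^N:\ G_y(z(t))=0\}.$$
Using $G_y$ as a coordinate in place of $G_0$, we see from (∗) that $Z$ is a vector bundle over $B$. It is therefore irreducible, and (b) follows.

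Finally, choose $\dim V_1$ points of $B$ such that evaluation at these points is injective on $V_1$. Evaluation embeds $\mathcal V$ in a sum of $\dim V_1$ copies of $\mathbb F[y]_{\deg\le b}$. Its projection to at least one copy has at least half the dimension of that copy. Specializing $\mathbf G$ generally gives (c). ∎

Let $\Omega\subset B\times S^{N+1}$ be the nonempty open set on which the inequality in (c) holds. Let $B^\circ$ be its image in $B$. This is a dense, open, $\mathbb T$-invariant subset.

**Lemma 3.** *There is a nonempty Zariski-open set $S_B\subset S$ such that, for all $F\in S_B$ and all $z\in B^\circ$, there exist $\mathbf G$ and $y$ with $(z,\mathbf G)\in\Omega$ and $G_y=F$.*

*Proof.* The map $(z,\mathbf G,y)\mapsto(z,G_y)$ is smooth, hence open. So the complement $\mathcal X$ of the image of $\Omega\times\mathbb C^N$ in $B^\circ\times S$ is closed.

Fix $z\in B^\circ$. For general $\mathbf G$, the image of $y\mapsto G_y$ misses the fibre $\mathcal X_z$. On the other hand, every nonempty subvariety of $S$ of codimension at most $N$ meets the image of a general affine map $\mathbb C^N\to S$. Indeed, some such map meets it transversally at a smooth point, and this persists under perturbation.

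Hence $\mathcal X_z$ is empty or has codimension greater than $N\ge\dim B$. It follows that $\mathcal X$ does not dominate $S$. Take for $S_B$ the complement of the closure of its image. ∎

Apply this construction to the irreducible components of $J_r$, then to the components of each $B\setminus B^\circ$, and so on. All these components are $\mathbb T$-invariant, because $\mathbb T$ is connected. By Noetherian induction, each $J_r$ is covered by finitely many sets $B^\circ$. Let $S^\circ$ be the intersection of the corresponding sets $S_B$, over all $2\le r\le k$. We shall prove Theorem B for $F\in S^\circ$.

## 4. Two estimates on a test curve

We use Harder–Narasimhan (HN) filtrations on $C$; see [L, §6.4]. Write $\mu_{\min}(\mathcal E)$ for the smallest HN slope of a bundle $\mathcal E$. Every coherent quotient $\mathcal Q$ of $\mathcal E$ satisfies
$$\deg\mathcal Q\ge\mu_{\min}(\mathcal E)\operatorname{rk}\mathcal Q .$$
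In characteristic zero, tensor products and symmetric powers of semistable bundles are semistable. Thus HN slopes add under these operations.

Fix a test curve of rank $r$. Let $\mathcal R$ and $\mathcal K$ be the image and kernel of the evaluation map
$$S\otimes\mathcal O_C\longrightarrow H^d\otimes\mathbb C[t]/(t^k),\qquad G\mapsto G(z(t)).$$
By (∗), $\mathcal R$ has rank $k$. Also, $\deg\mathcal R\le kdh$.

**Lemma 4.** *There is an effective divisor $\Delta$ of degree $4kh+du$ such that $\mathcal R\supset H^d(-\Delta)\otimes\mathbb C[t]/(t^k)$.*

*Proof.* Choose constant linear forms $\ell_1,\ell_2$ such that
$$W=\ell_1(z_0)\ell_2(z_1)-\ell_2(z_0)\ell_1(z_1)\in H^0(C,H^2)$$
is nonzero. Put $\Delta=dU+2k\operatorname{div}W$.

Work in the local ring $\mathcal O$ at a point of $C$, with $H$ trivialized. Choose a coordinate $\ell$ such that $\ell_0=\ell(z_0)$ is a local equation of $U$. Put
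$$\eta=\ell_1(z_0)\ell_2-\ell_2(z_0)\ell_1,\qquad \theta=t/(W\ell_0).$$
Since $\eta(z(t))=Wt+O(t^2)$, we have
$$\ell(z(t))\in\ell_0\,(1+\theta\mathcal O[\theta]),\qquad
\eta(z(t))\in W^2\ell_0\,\theta\,(1+\theta\mathcal O[\theta]).$$
So for $0\le j<k$, the form $\ell^{d-j}\eta^j$ evaluates to an element of $\ell_0^dW^{2j}\theta^j(1+\theta\mathcal O[\theta])$. The $\mathcal O$-span of these values contains $\ell_0^dW^{2k}\mathcal O[\theta]$, and hence contains $\ell_0^dW^{2k}\mathcal O[t]$. ∎

The next estimate improves as $r$ grows. This compensates exactly for the growth of $N=r(k+\nu)$.

**Lemma 5.** *Put $\lambda=2k/r$. Every coherent quotient $\mathcal Q$ of $\mathcal K$ satisfies*
$$\deg\mathcal Q\ge-\lambda h\operatorname{rk}\mathcal Q-2k^2h-kdu .\tag{4}$$

*Proof.* *Step 1: linear forms.* Let $\mathcal P$ be the trivial bundle of linear forms on $\mathbb C^{M+1}$. Evaluation at $z_0$ gives
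$$0\to\mathcal M\to\mathcal P\to H(-U)\to0 .$$
Let $0=\mathcal M_0\subset\dots\subset\mathcal M_s=\mathcal M$ be the HN filtration, and write $-w_i$ for the slope of $\mathcal M_i/\mathcal M_{i-1}$. Then $0\le w_1<\dots<w_s\le h$. Put $w_0=0$ and $c_i=\operatorname{rk}(\mathcal M/\mathcal M_i)$. Summation by parts gives
$$\sum_{i=0}^{s-1}(w_{i+1}-w_i)\,c_i=h-u .$$

Put $\Lambda=\mathbb C(C)[t]/(t^k)$. The values of $\mathcal M_i$ on $z(t)$ generate an ideal $(t^{\kappa_i})$ of $\Lambda$, where $1\le\kappa_i\le k$ and $\kappa_0=k$. The forms in $\mathcal M_i$ annihilate $z_0,\dots,z_{\kappa_i-1}$, so $\min(\kappa_i,r)\le c_i+1$. Treating the cases $\kappa_i\le r$ and $\kappa_i>r$ separately, we get
$$\kappa_i-1\le\frac{k-1}{r-1}\,c_i .$$

Call $\mathbf j=(j_1,\dots,j_s)\in\mathbb N^s$ *admissible* if
$$j_{i+1}+\dots+j_s<\kappa_i\qquad(0\le i<s).$$
The zero index is admissible. Decreasing an entry preserves admissibility, and admissible indices satisfy $|\mathbf j|<k$. Put $w(\mathbf j)=\sum j_iw_i$. For admissible $\mathbf j$,
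$$w(\mathbf j)=\sum_{i=0}^{s-1}(w_{i+1}-w_i)(j_{i+1}+\dots+j_s)
\le\frac{k-1}{r-1}\,h\le(\lambda-1)h .\tag{5}$$
The last inequality follows from $(k-r)(r-2)\ge0$.

*Step 2: a filtration of $\operatorname{Sym}^d\mathcal P$.* Take a local frame of $\mathcal P$ adapted to the $\mathcal M_i$. A monomial of degree $d$ in this frame has *type* $\mathbf j$ if it has $j_i$ factors from the block $\mathcal M_i/\mathcal M_{i-1}$, for each $i$. Its remaining $d-|\mathbf j|$ factors equal the frame element outside $\mathcal M$.

Order the types lexicographically. The monomials of type $\ge\mathbf j$ span a subbundle that does not depend on the adapted frame. The graded piece of type $\mathbf j$ is semistable of slope
$$(d-|\mathbf j|)(h-u)-w(\mathbf j).\tag{6}$$

This filtration induces a filtration on $\Lambda$, which is generically a quotient of $\operatorname{Sym}^d\mathcal P$ by (∗). We claim that nonadmissible types give zero graded pieces of $\Lambda$.

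Let $\psi$ be a monomial of type $\mathbf j$, and suppose $j_{i+1}+\dots+j_s\ge\kappa_i$. Let $\psi'$ be the product of its factors from the first $i$ blocks, and let $e$ be the degree of $\psi'$. On $z(t)$, the monomial $\psi$ vanishes to order at least
$$o=\operatorname{ord}_t\psi'(z(t))+\kappa_i\ge e+1 .$$
If $o\ge k$, its value is zero. Otherwise $i\ge1$, and we can choose $\eta$ in the generic fibre of $\mathcal M_i$ that vanishes to order exactly $\kappa_i$. Since $d-e-1\ge k-o$, observation (∗) gives a form $\psi''$ of degree $d-e-1$ such that $\psi$ and $\psi'\eta\psi''$ have the same value in $\Lambda$. Every monomial of $\psi'\eta\psi''$ has type greater than $\mathbf j$. This proves the claim.

So the admissible graded pieces of $\Lambda$ have total dimension $k$.

*Step 3: grouping the other types.* Consider the nonadmissible indices $\mathbf j=(j_1,\dots,j_i,0,\dots,0)$, with $j_i\ge1$, that become admissible when $j_i$ is lowered by one. To each of them attach the lexicographic interval
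$$I(\mathbf j)=\{\mathbf j':\ j'_1=j_1,\ \dots,\ j'_{i-1}=j_{i-1},\ j'_i\ge j_i\}.$$
These intervals partition the nonadmissible types. To find the interval containing $\mathbf j'$, build $\mathbf j'$ from zero in unit steps, working from left to right, and stop at the first nonadmissible index.

For such a $\mathbf j$ we have $|\mathbf j|\le k\le d$. By (5) and $w_i\le h$, we also have $w(\mathbf j)\le\lambda h$. Multiplication exhibits the subquotient of $\operatorname{Sym}^d\mathcal P$ belonging to $I(\mathbf j)$ as a quotient of
$$\operatorname{Sym}^{j_1}\mathcal M_1\otimes\dots\otimes\operatorname{Sym}^{j_i}\mathcal M_i\otimes\operatorname{Sym}^{d-|\mathbf j|}\mathcal P .$$
Its minimal slope is therefore at least $-\lambda h$.

Coarsen the filtration by merging each interval into a single piece. Every piece now has minimal slope at least $-\lambda h$. By (5) and (6), the admissible pieces have slope at least $(d-k)(h-u)-\lambda h$.

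*Step 4: the estimate.* Write $\mathcal Q=\mathcal K/\mathcal I$ and put $\mathcal B=(S\otimes\mathcal O_C)/\mathcal I$. There is an exact sequence
$$0\to\mathcal Q\to\mathcal B\to\mathcal R\to0 .$$
Let $\mathcal B'$ be the image of $\operatorname{Sym}^d\mathcal P$ in $\mathcal B$, with the induced filtration. Its graded pieces are quotients of those in Step 3. They surject generically onto the graded pieces of $\Lambda$, so the admissible ones have total rank at least $k$.

The sheaf $\mathcal B/\mathcal B'$ is globally generated, so it has nonnegative degree. Summing degrees gives
$$\deg\mathcal B\ge k(d-k)(h-u)-\lambda h\,(\operatorname{rk}\mathcal Q+k).$$
Subtract $\deg\mathcal R\le kdh$ and use $\lambda\le k$ to obtain (4). ∎

## 5. Proof of Theorem B

Fix $F\in S^\circ$, a test curve of rank $r$, and a divisor $E$ as in the theorem. We may assume $\deg E>\deg\Delta$. Choose an effective divisor $E'\le\max(E-\Delta,0)$ with
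$$\deg E'=\deg E-\deg\Delta .$$
By Lemma 4, $F(z(t))$ is a section of $\mathcal R(-E')$. The bundle $\mathcal R(-E')$ contains the full-rank subsheaf $H^d(-\Delta-E')^{\oplus k}$, whose summands have degree $dh-\deg E\ge0$. Hence
$$\mu_{\min}(\mathcal R(-E'))\ge0 .\tag{7}$$

One of the sets $B^\circ$ of Section 3 contains $z(c)$ for general $c$. Take the corresponding $p$, $b$ and $P_i$. Lemma 3, applied at one such point, gives constant data $\mathbf G$ and $y^0$ with $G_{y^0}=F$. By semicontinuity of rank, the inequality in Proposition 2(c) also holds for this $\mathbf G$ at the generic point of $C$.

**A bundle of variations.** Keep $G_1,\dots,G_N$ fixed, and put $\widetilde S=S\oplus\mathbb C^N$. Consider the surjection
$$\widetilde S\otimes\mathcal O_C\to\mathcal R,\qquad
(G,y)\mapsto\Big(G+\sum_{i=1}^N y_iG_i\Big)(z(t)).$$
Its kernel is isomorphic to $\mathcal K\oplus\mathcal O_C^N$. Let $\mathcal T$ be the inverse image of $\mathcal R(-E')$. The constant vector $(G_0,y^0)$ is a global section of $\mathcal T$.

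By (7), $\mu_{\min}(\mathcal T/\mathcal K)\ge0$. So (4) also holds for every quotient of $\mathcal T$.

Write the HN slopes of $\mathcal T$, repeated according to rank, as $-\omega_1,-\omega_2,\dots$. Apply (4) to the HN quotient with slopes less than $-\lambda h$. With $x^+=\max(x,0)$, this gives
$$\sum_l(\omega_l-\lambda h)^+\le2k^2h+kdu .$$
Now $\lambda N=2k(k+\nu)\le\frac94k^2$. Thus every set $I$ of $N$ indices satisfies
$$\sum_{l\in I}\omega_l^+\le\tfrac{17}4k^2h+kdu .\tag{8}$$

**The auxiliary polynomials on this bundle.** Let $\tau_i\le22kp$ be the degree of $P_i$ in $z$. Then
$$(G,y)\mapsto P_i\big(z,(G,G_1,\dots,G_N),y\big)$$
is a polynomial on $\widetilde S\otimes\mathcal O_C$ with values in $H^{\tau_i}$. By Proposition 2(b), it vanishes to order at least $p$ along the kernel of the surjection onto $\mathcal R$. This holds over general points of $C$, and hence identically.

Split the surjection locally. Every monomial of our polynomial has degree at least $p$ in the coordinates of $\mathcal R$. On $\mathcal T$, these coordinates are divisible by a local equation of $E'$. So the restriction of the polynomial to $\mathcal T$ takes values in $H^{\tau_i}(-pE')$. Translating by the section $(G_0,y^0)$ gives
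$$\Phi_i\in\bigoplus_{e\ge0}H^0\big(C,\ H^{\tau_i}(-pE')\otimes\operatorname{Sym}^e\mathcal T^*\big).$$

Choose a basis of the generic fibre of $\mathcal T$ that is adapted to the HN filtration and has $N$ members spanning $0\oplus\mathbb C(C)^N$. This is possible because two filtrations of a vector space can be split simultaneously. Let $I$ index these $N$ members, and let $\xi_l$ be the dual coordinates.

The monomials $\xi^\gamma$ of degree $e$ form a basis adapted to the HN filtration of $\operatorname{Sym}^e\mathcal T^*$, with slopes $\sum\gamma_l\omega_l$. A global section of any bundle lies in the part of its HN filtration with nonnegative slopes. Therefore every monomial occurring in any $\Phi_i$ satisfies
$$\sum_l\gamma_l\omega_l\ge x,\qquad\text{where } x=p\deg E'-22kph .\tag{9}$$

**Counting monomials.** Restrict the $\Phi_i$ to $0\oplus\mathbb C(C)^N$. We obtain polynomials of degree at most $b$ in the variables $\xi_l$, $l\in I$. By Proposition 2(c), they span at least half the space of all such polynomials. So at least half of the monomials of degree at most $b$ in these variables satisfy (9).

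Over all monomials of degree at most $b$ in $N$ variables, each exponent has mean $b/(N+1)$. Markov's inequality and (8) give
$$x\le\frac{2b}{N+1}\sum_{l\in I}\omega_l^+
\le\frac{22p}{k}\Big(\frac{17}4k^2h+kdu\Big).$$
Hence $\deg E'\le115.5\,kh+22\,du$. Adding $\deg\Delta=4kh+du$ proves Theorem B. ∎

## 6. Entire curves

Let $f:\mathbb C\to Y$ be an entire curve, and write $T(\rho)=T_f(\rho,A)$. We first choose a lift of $f$ to the cone with controlled growth.

**Lemma 6.** *There is a holomorphic lift $\widehat f:\mathbb C\to\widehat Y$ with the following property. For every $e\ge1$, every $G\in H^0(Y,A^e)$ with $g=G(\widehat f)\not\equiv0$, and every $j\ge1$,*
$$m(\rho,g^{(j)}/g)=o(T(\rho))\quad\|.$$

*Proof.* If $f$ is rational, take a polynomial lift. Otherwise $\log\rho=o(T(\rho))$.

Choose a linear form $\ell$ that does not vanish at $f(0)$. Let $a_1,a_2,\dots$ be the zeros of $f^*\ell$, repeated according to multiplicity and ordered by modulus. Put $q_i=\lceil\sqrt i\,\rceil$, and form the Weierstrass product
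$$\phi(\zeta)=\prod_iE_{q_i-1}(\zeta/a_i).$$
The elementary factors satisfy $\log|E_{q-1}(w)|\le q|w|^q$ for all $w$. Choose the lift with $\ell(\widehat f)=\phi$.

Let $1<R<R'$. By the First Main Theorem, there is a constant $c\ge0$ such that $i\log(R'/|a_i|)\le T(R')+c$ for all $i$. Given $\varepsilon>0$, we have $q_i\le\varepsilon i$ for all but finitely many $i$. For those $i$,
$$(R/|a_i|)^{q_i}\le \exp\big(\varepsilon(T(R')+c)\big)\,(R/R')^{q_i}.$$
Each integer $q$ occurs at most $2q$ times among the $q_i$. Summing gives
$$\log\max_{|\zeta|=R}|\phi(\zeta)|
\le C_\varepsilon R^{C_\varepsilon}
+\frac{4\exp\big(\varepsilon(T(R')+c)\big)}{(1-R/R')^{3}} .$$

Take $R=\rho+1/T(\rho)$ and $R'=\rho+2/T(\rho)$. By Borel's lemma, $T(R')\le2T(\rho)$ outside a set of finite measure that does not depend on $\varepsilon$.

The quotient $g/\phi^e$ is a rational function of $f$, so $T(R,g)=O(T(R)+T(R,\phi))$. It follows that
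$$\log^+T(R,g)\le2\varepsilon T(\rho)+O_\varepsilon\big(\log\rho+\log T(\rho)\big)\quad\|.$$
Since $\varepsilon$ is arbitrary, the left side is $o(T(\rho))$. Now apply the lemma on the logarithmic derivative in its two-radius form [GO, Ch. 3]:
$$m(\rho,g^{(j)}/g)=O\Big(1+\log^+T(R,g)+\log R+\log^+\frac1{R-\rho}\Big).\qquad∎$$

### Proof of Theorem A

Choose $F\in S^\circ$ with smooth zero divisor $D$. These divisors form a nonempty Zariski-open subset of $|A^d|$. Given an entire curve $f$, take the lift from Lemma 6 and put
$$\mathbf f=\big(\widehat f^{(j)}/j!\big)_{0\le j<k}:\ \mathbb C\to J .$$

Let $r\ge2$ be the minimum of $k$ and the dimension of the linear span of $\widehat f(\mathbb C)$. By the Wronskian criterion, $\mathbf f(\zeta)\in J_r$ outside a discrete set. Let $X$ be the Zariski closure of the image of $[\mathbf f]$ in $\mathbb P^{(M+1)k-1}$. A dense open subset of $X$ lies in the projectivization of $J_r$.

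Choose a projective resolution $\widetilde X\to X$, and let $\mathsf H$ be the pullback of the hyperplane class. This class is big. By Lemma 1, the $F^{[j]}$ are regular sections of $d\mathsf H$. After further blowups, we can define two divisors as follows.

* $\mathsf U$ is the common zero divisor of the coordinates of $z_0$.
* If $f(\mathbb C)\not\subset D$, then $\mathsf E$ is the common zero divisor of the $F^{[j]}$. If $f(\mathbb C)\subset D$, all the $F^{[j]}$ vanish identically on $\widetilde X$, and we put $\mathsf E=d\mathsf H$.

Consider any curve in $\widetilde X$ that meets the open set lying over $J_r$. Its normalization is a test curve. Apply Theorem B to it. In the first case, take for $E$ the pullback of $\mathsf E$, provided the curve is not contained in $\mathsf E$. In the second case, take any effective divisor of degree $dh$. We find that
$$119.5\,k\,\mathsf H+23d\,\mathsf U-\mathsf E$$
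has nonnegative degree on every curve not contained in a fixed proper closed subset.

By [BDPP, Theorem 0.2], a divisor on a projective manifold is pseudoeffective if it has nonnegative degree on the general member of every covering family of curves. So our class is pseudoeffective. Adding $\frac k4\mathsf H$ makes it big, and some positive multiple is then effective.

The curve $[\mathbf f]$ lifts to a Zariski-dense entire curve in $\widetilde X$. The First Main Theorem for this lift gives
$$T(\rho,\mathsf E)\le119.75\,k\,T(\rho,\mathsf H)+23d\,T(\rho,\mathsf U)+O(1).\tag{10}$$

Write $\oint$ for the mean over $|\zeta|=\rho$. The map $\widehat f$ has no zeros, so Lemma 6, applied to its nonzero coordinates, gives
$$T(\rho,\mathsf U)=\oint\log\frac{\|\mathbf f\|}{\|\widehat f\|}+O(1)=o(T(\rho))\quad\|.$$
Also, $T(\rho,\mathsf H)=T(\rho)+T(\rho,\mathsf U)+O(1)$.

If $f(\mathbb C)\subset D$, inequality (10) now gives $d\le119.75\,k$, which is false. Hence $D$ contains no entire curve.

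Therefore $g=F(\widehat f)\not\equiv0$, and $F^{[j]}(\mathbf f)=g^{(j)}/j!$. At a zero of $g$ of order $l$, the functions $g,g',\dots,g^{(k-1)}$ have a common zero of order exactly $l-\min(l,k-1)$. Using Lemma 6 once more, we get
$$
\begin{aligned}
T(\rho,\mathsf E)
&=\oint\log\frac{\|\mathbf f\|^d}{\max_{j<k}|g^{(j)}|}+N_f(\rho,D)-N_f^{(k-1)}(\rho,D)+O(1)\\
&\ge m_f(\rho,D)+N_f(\rho,D)-N_f^{(k-1)}(\rho,D)-o(T(\rho))\\
&=d\,T(\rho)-N_f^{(k-1)}(\rho,D)-o(T(\rho))\quad\|.
\end{aligned}
$$
Combine this with (10), and absorb the error terms into $\frac k4T(\rho)$. The result is
$$(d-120k)\,T(\rho)\le N_f^{(k-1)}(\rho,D)\quad\|.$$
The other statements in assertion 2 follow, since $N_f^{(k-1)}\le N_f$, $N_f^{(k-1)}\le(k-1)N_f^{(1)}$ and $d-120k\ge k$.

*Assertion 1.* We have shown that neither $D$ nor $Y\setminus D$ contains an entire curve. By Brody's theorem [Br], a compact complex manifold without entire curves is Kobayashi hyperbolic, so $D$ is hyperbolic. By Green's theorem [Gr], the absence of entire curves in both the smooth divisor $D$ and its complement implies that the complement is hyperbolically embedded.

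*Assertion 3.* Suppose that all intersections of $f$ with $D$ have multiplicity at least $\mu$. Then
$$N_f^{(k-1)}(\rho,D)\le\frac{k-1}{\mu}N_f(\rho,D)\le\frac{k-1}{k}(d-120k)\,T(\rho)+O(1).$$
This contradicts assertion 2. Moreover, $d\ge121k$ implies $kd/(d-120k)\le121k$.

*Assertion 4.* An entire curve in the cyclic cover projects to an entire curve in $Y$. The projection is not contained in $D$, and all its intersection multiplicities with $D$ are divisible by $\mu$. Assertion 3 excludes this, and Brody's theorem applies.

*The explicit bound.* Put $x=n+3\ge5$ and $d_0=750\,x\log x$. Then $d_0\le x^6$, so
$$121(x\log d_0+1)\le726\,x\log x+121\le d_0 .$$
The function $d\mapsto d-121x\log d$ is increasing for $d\ge121x$. Hence $d\ge121k$ for every $d\ge d_0$. ∎
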